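\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\Rz}{\mathscr R}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Riesz transforms via harmonic functions]{Riesz and quasi-Riesz transforms via harmonic functions on arbitrary manifolds and cable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the $L^p$ boundedness, $p>2$, of the Riesz transform on an arbitrary complete Riemannian manifold. The condition involves only harmonic functions and volumes of sets. Earlier characterizations of this kind require volume doubling and Gaussian heat kernel bounds; here nothing is assumed. In its simplest form, the result says that the Riesz transform is of restricted weak type $(p,p)$ if and only if, for every set $S$ and every $N\ge1$, there is an open set at most $N$ times larger than $S$ whose harmonic functions have at most a fraction $CN^{2/p-1}$ of their energy in $S$. We also prove a converse to Bakry's theorem: the Riesz transform is bounded for some $p>2$ if and only if a weak form of Bochner's inequality holds. The criteria extend to cable systems and, except for the last one, to graphs and quasi-Riesz transforms. As a consequence, doubling and a reverse H\"older inequality for gradients of harmonic functions imply the boundedness of the Riesz transform, with no Poincar\'e inequality and no heat kernel estimate.
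\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $a\lesssim b$ when $a\le Cb$ with $C$ independent of the functions and sets under consideration, and $a\simeq b$ when $a\lesssim b\lesssim a$. Functions are real valued, and $\fint$ denotes an average.

Consider a complete connected Riemannian manifold $M$, with measure $m$, gradient $\nabla$ and nonnegative Laplacian $\Delta$. Strichartz \cite{St} asked for which $M$ and which $p\in(1,\infty)$ one has the Riesz and reverse Riesz inequalities
\begin{equation}\tag{$\mathrm R_p$}
\|\nabla f\|_p\lesssim\|\Delta^{1/2}f\|_p,
\end{equation}
\begin{equation}\tag{$\mathrm{RR}_p$}
\|\Delta^{1/2}f\|_p\lesssim\|\nabla f\|_p .
\end{equation}
We understand $(\mathrm R_p)$ as the $L^p$ boundedness of $\Rz=\nabla\Delta^{-1/2}$. It implies $(\mathrm{RR}_{p'})$ by duality. For $p\le2$ it holds on every manifold, as R.~Chen, Jiang, B.~Li and H.-Q.~Li recently showed \cite{CJLL}. For $p>2$ the answer depends on the geometry. It is positive when the Ricci curvature is nonnegative \cite{Ba}, and more generally when $|\nabla e^{-t\Delta}f|^2\lesssim e^{-t\Delta}|\nabla f|^2$ \cite{CDLY}. It is negative for large $p$ on connected sums of Euclidean spaces \cite{CD,CCH} and on some cones \cite{Li}, and for all $p>2$ on the Vicsek manifold \cite{CCFR}.

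To describe the known criteria for $p>2$, recall the doubling condition and the Poincar\'e inequality on balls $B$ of radius $r_B$,
\begin{equation}\tag{D}
m(2B)\lesssim m(B),
\end{equation}
\begin{equation}\tag{$\mathrm P_p$}
\int_B\Big|f-\fint_Bf\Big|^p\lesssim r_B^p\int_B|\nabla f|^p,
\end{equation}
and the reverse H\"older inequality for functions $h$ harmonic in $2B$,
\begin{equation}\tag{$\mathrm{RH}_p$}
\Big(\fint_B|\nabla h|^p\Big)^{2/p}\lesssim\fint_{2B}|\nabla h|^2 .
\end{equation}
Under (D) and $(\mathrm P_2)$, the range of exponents in $(\mathrm R_p)$ was described in \cite{ACDH} through gradient estimates for the heat semigroup. Shen \cite{Sh} discovered that $(\mathrm R_p)$ and $(\mathrm{RH}_p)$ are equivalent for divergence form operators on $\R^n$. This elliptic criterion was carried over to manifolds satisfying (D) and $(\mathrm P_2)$ by Auscher and Coulhon \cite{AC}, for $p$ near $2$. Bernicot and Frey \cite{BF}, and Coulhon, Jiang, Koskela and Sikora \cite[Theorem 1.9]{CJKS}, obtained versions for all $p>2$ under (D), a Gaussian upper bound for the heat kernel, and $(\mathrm P_p)$. Jiang \cite{Ji} treated manifolds with ends, again with (D), a Gaussian bound and Poincar\'e inequalities on the ends.

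These hypotheses exclude spaces of exponential growth, and also fractal-like spaces. On the latter, one studies the quasi-Riesz transforms $\nabla e^{-\Delta}\Delta^{-\gamma}$ of L.~Chen \cite{Ch}. Devyver, Russ and Yang \cite{DRY} bounded them on cable systems by combining an estimate for harmonic functions with sub-Gaussian heat kernel bounds. Devyver and Russ \cite{DR} studied the reverse inequalities on the Vicsek cable system, and asked what happens on other cable systems and manifolds. The sharp orders are now known for Vicsek graphs \cite{Fe} and Ahlfors regular trees \cite{BCC}.

In this paper we show that, for $p>2$, harmonic functions decide the boundedness of Riesz and quasi-Riesz transforms with no geometric hypothesis. Two changes to $(\mathrm{RH}_p)$ make this possible: balls are replaced by arbitrary sets, and the energy on the right-hand side is taken over the whole space.

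\subsection{The setting}

Let $(X,d)$ be a locally compact separable metric space, $m$ a Radon measure with full support, and $(\calE,\calF)$ a regular Dirichlet form on $L^2(X,m)$, with nonnegative generator $\Delta$. We write $\calE(f)=\calE(f,f)$ and make two assumptions.
\begin{itemize}
\item There are a separable Hilbert space $\mathcal H$ and a linear map $\nabla:\calF\to L^2(X,m;\mathcal H)$ with $\calE(f)=\int_X|\nabla f|^2\,dm$.
\item If $\calE(f)=0$, then $f$ is constant.
\end{itemize}
We call $X$ \emph{local} if $\nabla\Phi(f_1,f_2)=\sum_i\partial_i\Phi(f_1,f_2)\nabla f_i$ for all bounded $f_1,f_2\in\calF$ and all $\Phi\in C^1(\R^2)$ with $\Phi(0)=0$.

A complete connected manifold is a local example, with $\calF=W^{1,2}(M)$ and $\nabla$ read in a measurable orthonormal frame. So is a connected cable system. An irreducible reversible Markov chain on a graph is a nonlocal example, with $\nabla f(x)=\big(\sqrt{p(x,y)/2}\,(f(y)-f(x))\big)_y$.

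For $\Omega\subset X$ open, let $\calF_0(\Omega)$ be the closure of $\calF\cap C_c(\Omega)$ in $\calF$. A function $h\in\calF$ is \emph{harmonic in $\Omega$} if $\calE(h,u)=0$ for all $u\in\calF_0(\Omega)$. It is \emph{subharmonic in $\Omega$} if $\calE(h,u)\le0$ for all nonnegative $u\in\calF_0(\Omega)$. These functions are always defined on all of $X$. The letter $S$ always denotes a measurable set with $0<m(S)<\infty$.

An operator $T$ is of \emph{restricted weak type $(p,p)$} if $m(\{|Tg|>t\})\lesssim t^{-p}m(E)$ whenever $|g|\le\one_E$ and $m(E)<\infty$.

\subsection{Statements of the results}

\begin{Def}
Let $2<p<\infty$. We say that $(\mathrm H_p)$ holds if there is $C>0$ with the following property. For every $S$ and every $N\ge1$, there is an open set $\Omega$ with $m(\Omega)\le Nm(S)$ such that
\begin{equation}\tag{$\mathrm H_p$}
\int_S|\nabla h|^2\,dm\le C N^{\frac2p-1}\,\calE(h)\qquad\text{for every $h$ harmonic in $\Omega$.}
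\end{equation}
\end{Def}

The main result is the following.

\begin{Thm}\label{thm:main}
Let $2<p<\infty$. The Riesz transform is of restricted weak type $(p,p)$ if and only if $(\mathrm H_p)$ holds. In particular,
$$(\mathrm R_p)\ \Longrightarrow\ (\mathrm H_p)\ \Longrightarrow\ (\mathrm R_q)\ \text{ for all }q\in[2,p).$$
\end{Thm}

This gives a formula for the critical exponent $p_+=\sup\{p\ge2:(\mathrm R_p)\text{ holds}\}$ of any manifold. Set
$$\theta(N)=\sup_S\ \inf_{m(\Omega)\le Nm(S)}\ \sup\Big\{\int_S|\nabla h|^2:\ h\text{ harmonic in }\Omega,\ \calE(h)\le1\Big\}.$$
Then
$$1-\frac2{p_+}=\min\Big(1,\ \liminf_{N\to\infty}\frac{\log(1/\theta(N))}{\log N}\Big).$$

To characterize $(\mathrm R_p)$ at a given exponent, one replaces $S$ by a weight and superposes harmonic functions.

\begin{Thm}\label{thm:strong}
Let $2<p<\infty$ and $r=p/(p-2)$. Then $(\mathrm R_p)$ holds if and only if there is $C>0$ with the following property. For every nonnegative $W\in L^r$, there are open sets $(\Omega_k)_{k\in\Z}$ with $\sum_k2^{kr}m(\Omega_k)\le C\|W\|_r^r$ such that
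\begin{equation}\tag{$\mathrm H_p^*$}
\int_XW\,\Big|\sum_k\nabla h_k\Big|^2dm\le\sum_k2^k\,\calE(h_k)
\end{equation}
for every finite family $(h_k)$ with $h_k$ harmonic in $\Omega_k$.
\end{Thm}

In both theorems the constants control each other in a way that depends only on the exponents.

\begin{Rem}
The connected sum $\R^n\#\R^n$, $n\ge3$, explains the form of these statements. There $(\mathrm R_p)$ holds exactly for $p<n$ \cite{CCH}. Yet $(\mathrm{RH}_p)$ fails for all $p>2$, as one sees by applying it on large balls to a nonconstant harmonic function of finite energy. So $(\mathrm{RH}_p)$ is not a necessary condition. Moreover $\Rz$ is of restricted weak type $(n,n)$ \cite{He}, so that $(\mathrm H_n)$ holds while $(\mathrm H_n^*)$ fails.
\end{Rem}

The next criterion involves no choice of open sets. When the Ricci curvature is nonnegative, Bochner's formula shows that $|\nabla h|^2$ is subharmonic wherever $h$ is harmonic. We ask only that gradients of harmonic functions inherit the mean value inequalities of subharmonic functions, up to a power.

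\begin{Def}
Let $0<a\le1$. The \emph{weak Bochner inequality} $(\mathrm B_a)$ holds if there is $C>0$ with the following property. Suppose that $S$, an open set $U$ and $\tau>0$ satisfy
\begin{equation}\label{eq:MV}
\int_S\xi\,dm\le\tau\int_X\xi\,dm\qquad\text{for every $\xi\ge0$ subharmonic in $U$.}
\end{equation}
Then
\begin{equation}\tag{$\mathrm B_a$}
\frac1{m(S)}\Big(\int_S|\nabla h|\,dm\Big)^2\le C\tau^a\int_X|\nabla h|^2\,dm\qquad\text{for every $h$ harmonic in $U$.}
\end{equation}
\end{Def}

\begin{Thm}\label{thm:bochner}
Let $X$ be local. Then $(\mathrm R_p)$ holds for some $p>2$ if and only if $(\mathrm B_a)$ holds for some $a>0$. More precisely, for $2<p<\infty$ and $0<a\le1$:
\begin{itemize}
\item[(i)] $(\mathrm B_a)$ implies $(\mathrm R_p)$ if $a>\frac{p-2}p$;
\item[(ii)] $(\mathrm R_p)$ implies $(\mathrm B_a)$ if $a<\frac{p-2}{2(p-1)}$.
\end{itemize}
\end{Thm}

We turn to quasi-Riesz transforms. For $0<\gamma\le\frac12$, put
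$$\Rz_\gamma=\nabla\Delta^{-\gamma}(I+\Delta)^{\gamma-1/2}.$$
This operator has order $\gamma$ at low frequencies, and $\Rz_{1/2}=\Rz$. If it is bounded on $L^p$, so is $\nabla e^{-\Delta}\Delta^{-\gamma}$, by analyticity of the heat semigroup. The reverse inequality $\|\Delta^{1-\gamma}e^{-\Delta}f\|_{p'}\lesssim\|\nabla f\|_{p'}$ then follows by duality, as in \cite{DR}.

\begin{Thm}\label{thm:quasi}
Let $2<p<\infty$ and $0<\gamma<\frac12$.
\begin{itemize}
\item[(i)] Theorems \ref{thm:main} and \ref{thm:strong} hold for $\Rz_\gamma$, if $\calE(h)$ is replaced by $\calE(h)+\|\Delta^\gamma h\|_2^2$ on the right of $(\mathrm H_p)$ and $(\mathrm H_p^*)$.
\item[(ii)] Let $(\mathrm H_{p,\gamma})$ be condition $(\mathrm H_p)$ with $\calE(h)$ replaced by $\calE(h)+\|h\|_2^{2-4\gamma}\calE(h)^{2\gamma}$. If $\Rz_\gamma$ is bounded on $L^p$, then $(\mathrm H_{p,\gamma})$ holds. If $(\mathrm H_{p,\gamma})$ holds, then $\Rz_\varepsilon$ is bounded on $L^q$ for $0<\varepsilon<\gamma$ and $2\le q<p$.
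\end{itemize}
\end{Thm}

Here are three applications. The first removes both the Poincar\'e inequality and the heat kernel bound from the implication $(\mathrm{RH}_p)\Rightarrow(\mathrm R_p)$. The metric $d$ need not be related to $\nabla$.

\begin{Cor}\label{cor:balls}
Assume {\rm(D)}, and let $2<p<\infty$.
\begin{itemize}
\item[(i)] $(\mathrm{RH}_p)$ implies $(\mathrm R_p)$.
\item[(ii)] Let $0<\gamma<\frac12$. Assume that, for all balls $B$ and all $h$ harmonic in $2B$,
\begin{equation}\label{eq:RHg}
\Big(\fint_B|\nabla h|^p\Big)^{2/p}\lesssim\fint_{2B}|\nabla h|^2+\Big(\fint_{2B}h^2\Big)^{1-2\gamma}\Big(\fint_{2B}|\nabla h|^2\Big)^{2\gamma}.
\end{equation}
Then $\Rz_\varepsilon$ is bounded on $L^q$ for $0<\varepsilon<\gamma$ and $2\le q<p$.
\end{itemize}
\end{Cor}

\begin{Cor}\label{cor:time}
Let $2<p<\infty$, and let $b$ be a measurable function with $b\simeq1$. Then $(\mathrm R_p)$ holds for $(m,\nabla,\Delta)$ if and only if it holds for $(bm,b^{-1/2}\nabla,b^{-1}\Delta)$. In particular, on any complete surface, $(\mathrm R_p)$ is invariant under conformal changes by a factor bounded above and below.
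\end{Cor}

\begin{Cor}\label{cor:plane}
Let $\omega>0$ be a smooth function on $\R^2$ such that $\omega\,dx$ is doubling for Euclidean discs. Equip $\R^2$ with the metric $\omega|dx|^2$, and let $\calF$ be the closure of $C_c^\infty$. For $2<p<\infty$, $(\mathrm R_p)$ holds if and only if $\omega$ belongs to the Muckenhoupt class $A_{p/(p-2)}$.
\end{Cor}

\begin{Ques}
Can the left-hand side of $(\mathrm B_a)$ be replaced by $\int_S|\nabla h|^2$ in Theorem \ref{thm:bochner}? Our proof of (ii) does not give this.
\end{Ques}

\noindent{\bf Idea of the proof of Theorem \ref{thm:main}:} a function $h$ is harmonic in $\Omega$ exactly when $g=\Delta^{1/2}h$ is harmonic in $\Omega$ for $A=\Delta^{1/2}$, and $A$ generates a sub-Markov semigroup. We use this last fact twice. First, a bounded function is within $O(m(\Omega)^{1/2})$, in $L^2$, of a function that is $A$-harmonic in $\Omega$ (Lemma \ref{lem:proj}). This replaces the Poincar\'e inequality and gives sufficiency. Second, the square of an $A$-harmonic function is $A$-subharmonic. For necessity, Maurey's factorization \cite{Ma} produces a weight $w$ with $\int_S|\Rz g|^2\le\int wg^2$. We then sweep $w$ out until its density is small, which can only increase the integral of $g^2$. The set over which $w$ is swept is $\Omega$.

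This sweeping, or partial balayage, is classical \cite{BS,Sa}. Its use for Riesz transforms is due to Ouyang, Spector and Stockdale \cite{OSS}, followed by \cite{CJLL}. They sweep the input function and obtain weak type $(1,1)$ bounds; here it is applied to the weight.

\section{Harmonic functions and $L^p$ quasi-Riesz inequalities}

In this section $2<p<\infty$, $\sigma=\frac12-\frac1p$ and $r=\frac p{p-2}$.

\subsection{Some elementary facts}

We treat all the transforms at once. A complete Bernstein function is a nonnegative function on $(0,\infty)$ with a holomorphic extension to $\mathbb C\setminus(-\infty,0]$ whose imaginary part is nonnegative in the upper half-plane. We extend it to $0$ by continuity. Two facts will be used \cite[Theorem 6.2, Propositions 7.1 and 13.1]{SSV}. If $\varphi\ne0$ is such a function, so is $x/\varphi(x)$. Moreover, $e^{-t\varphi(\Delta)}$ is an average of the operators $e^{-s\Delta}$ with respect to a sub-probability measure.

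\begin{Def}
A complete Bernstein function $\varphi$ is \emph{admissible} if $\sqrt x\le\varphi(x)\le C(1+\sqrt x)$ for some $C$. For such a function we set
$$A=\psi(\Delta),\quad\psi(x)=\frac x{\varphi(x)},\qquad Tg=\lim_{\eta\downarrow0}\nabla(\varphi(\Delta)+\eta)^{-1}g\quad(g\in L^2).$$
\end{Def}

The functions $\sqrt x$ and $x^\gamma(1+x)^{1/2-\gamma}$ are admissible, and give $T=\Rz$ and $T=\Rz_\gamma$. By the spectral theorem, the limit defining $T$ exists in $L^2$ and $\|T\|_{2\to2}\le1$. Both $\varphi(\Delta)$ and $A$ have domain $\calF$, we have $\ker A=\ker\Delta\subset\ker T$, and
$$T\varphi(\Delta)f=\nabla f,\qquad\calE(f,u)=\langle\varphi(\Delta)f,Au\rangle\qquad(f,u\in\calF).$$
Put $G_s=(s+A)^{-1}$. By the facts just recalled, $sG_s$ preserves positivity and is a contraction on $L^1$, $L^2$ and $L^\infty$.

Let $P_\Omega$ be the orthogonal projection of $L^2$ onto the closure of $A\calF_0(\Omega)$. Then
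\begin{equation}\label{eq:harm}
h\text{ is harmonic in }\Omega\iff P_\Omega\,\varphi(\Delta)h=0 .
\end{equation}

We fix an admissible $\varphi$. In this section, $(\mathrm H_p)$ and $(\mathrm H_p^*)$ are understood with $\|\varphi(\Delta)h\|_2^2$ in place of $\calE(h)$. No constant below depends on $\varphi$ except through the stated hypotheses.

\begin{Lem}\label{lem:proj}
Let $\Omega$ be open with $m(\Omega)<\infty$, and let $g\in L^2$ have decreasing rearrangement $g^*$. Then
$$\|P_\Omega g\|_2\le2\,m(\Omega)^{1/2}\|g\|_\infty,\qquad\|P_\Omega g\|_2^2\le9\int_0^{m(\Omega)}g^*(t)^2\,dt .$$
\end{Lem}

\begin{proof}
Let $u\in\calF_0(\Omega)\subset L^1$ and $Q=sG_s$. Since $u$ vanishes outside $\Omega$ and $\|Qu\|_1\le\|u\|_1$,
$$\int_{X\setminus\Omega}|u-Qu|=\int_{X\setminus\Omega}|Qu|\le\int_\Omega|u|-\int_\Omega|Qu|\le\int_\Omega|u-Qu| .$$
Now $s(u-Qu)=QAu\to Au$ in $L^2$ as $s\to\infty$. Fatou's lemma gives
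$$\|Au\|_1\le2\int_\Omega|Au|\le2\,m(\Omega)^{1/2}\|Au\|_2,$$
and the first bound follows by duality. For the second, let $\lambda=g^*(m(\Omega))$ and split $g$ according to whether $|g|>\lambda$. Then $\|P_\Omega g\|_2\le\|g\one_{\{|g|>\lambda\}}\|_2+2\lambda\,m(\Omega)^{1/2}$, which gives the claim.
\end{proof}

Recall that $\calF_0(\Omega)$ consists of the $u\in\calF$ whose quasi-continuous version vanishes quasi-everywhere (q.e.) outside $\Omega$ \cite[Corollary 2.3.1 and Theorem 4.4.3]{FOT}. For a measurable set $E$, let $\calF_E=\{u\in\calF:u=0\text{ a.e. outside }E\}$.

\begin{Lem}\label{lem:open}
If $m(E)<\infty$, there is an open set $\Omega$ with $m(\Omega)\le2m(E)$ and $\calF_E\subset\calF_0(\Omega)$.
\end{Lem}

\begin{proof}
We may assume $m(E)>0$. Choose Borel quasi-continuous functions $u_n$ forming a dense sequence in $\calF_E$. The set $\bigcup_n\{u_n\ne0\}$ has measure at most $m(E)$. By outer regularity it lies in an open set $\Omega$ with $m(\Omega)\le2m(E)$. Every $u_n$ belongs to the closed space $\calF_0(\Omega)$.
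\end{proof}

\subsection{From harmonic functions to the Riesz transform}

In the next two proofs we may assume that $\varphi(0)>0$. Indeed, the hypotheses for $\varphi$ imply those for $\varphi+\eta$ with the same constants, and the conclusions pass to the limit $\eta\to0$ by Fatou's lemma. Then $\varphi(\Delta):\calF\to L^2$ is bijective. By \eqref{eq:harm}, every $g\in L^2$ with $P_\Omega g=0$ is of the form $\varphi(\Delta)h$ with $h$ harmonic in $\Omega$, and $Tg=\nabla h$.

The hypothesis of the first statement follows from $(\mathrm H_p)$ by Cauchy--Schwarz.

\begin{Pro}\label{pro:suff}
Assume that, for every $S$ and $N\ge1$, there is an open set $\Omega$ with $m(\Omega)\le4Nm(S)$ such that
$$\int_S|\nabla h|\le C_0N^{-\sigma}m(S)^{1/2}\|\varphi(\Delta)h\|_2\qquad\text{for all $h$ harmonic in $\Omega$.}$$
Then $T$ is of restricted weak type $(p,p)$. For $2\le q<p$, it is bounded on $L^q$, with a bound depending only on $p$, $q$ and $C_0$.
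\end{Pro}

\begin{proof}
Let $|g|\le\one_E$ with $m(E)<\infty$. We claim that, for every $S$,
\begin{equation}\label{eq:claim}
\int_S|Tg|\lesssim m(S)^{1-1/p}m(E)^{1/p}.
\end{equation}
If $m(E)\le m(S)$, this follows from $\|T\|_{2\to2}\le1$. Otherwise choose $J\ge0$ with $2^Jm(S)\le m(E)<2^{J+1}m(S)$. Let $\Omega_j$ be the union of the sets given by the hypothesis for $N=1,2,4,\dots,2^j$, and let $P_j=P_{\Omega_j}$. The sets $\Omega_j$ increase, and $m(\Omega_j)\le2^{j+3}m(S)$. Write
$$g=P_0g+\sum_{j=0}^Jg_j,\qquad g_j=(P_{j+1}-P_j)g\ \ (j<J),\qquad g_J=(I-P_J)g .$$
Then $P_jg_j=0$. Lemma \ref{lem:proj} and the choice of $J$ give $\|P_0g\|_2^2\lesssim m(S)$ and $\|g_j\|_2^2\lesssim2^jm(S)$. Hence
$$\int_S|Tg|\lesssim m(S)+\sum_{j=0}^J2^{-j\sigma}2^{j/2}m(S)\lesssim2^{J/p}m(S),$$
which proves \eqref{eq:claim}. Taking $S=\{|Tg|>t\}$ gives the restricted weak type. The $L^q$ bounds follow from the Marcinkiewicz theorem for restricted weak type estimates.
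\end{proof}

\begin{Pro}\label{pro:suffstrong}
If $(\mathrm H_p^*)$ holds, then $T$ is bounded on $L^p$.
\end{Pro}

\begin{proof}
Let $g\in L^2\cap L^p$, and let $W\ge0$ with $\|W\|_r=1$. Replacing $\Omega_k$ by $\bigcup_{j\ge k}\Omega_j$, we may assume that the sets $\Omega_k$ decrease. Their measures $m_k$ still satisfy $\sum2^{kr}m_k\lesssim1$. With $P_k=P_{\Omega_k}$, write
$$g-P_ng=(I-P_{-n})g+\sum_{-n<k\le n}(P_{k-1}-P_k)g .$$
The first term on the right is annihilated by $P_{-n}$, and the term of index $k$ by $P_k$. By $(\mathrm H_p^*)$ and Lemma \ref{lem:proj},
$$\int W|T(g-P_ng)|^2\le2^{-n}\|g\|_2^2+9\int_0^\infty g^*(t)^2\Lambda(t)\,dt,\qquad\Lambda(t)=\sum_{k:\,m_{k-1}>t}2^k .$$
The sum $\Lambda(t)$ is at most twice its largest term, so $\int_0^\infty\Lambda^r\le2^r\sum2^{kr}m_{k-1}\lesssim1$. By H\"older's inequality, the last integral is $\lesssim\|g\|_p^2$. Since $m_n\to0$, Lemma \ref{lem:proj} gives $P_ng\to0$ in $L^2$. Thus $\int W|Tg|^2\lesssim\|g\|_p^2$ by Fatou's lemma. It remains to take the supremum over $W$.
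\end{proof}

\subsection{A mean value inequality}

The next lemma is a version of the decompositions in \cite{BS,OSS,CJLL}. We include a proof, because we need monotonicity in $w$. The lemma also holds with $\Delta$ in place of $A$, with the same proof.

For $w\in L^2$, let $\bar w$ be its projection onto $\ker\Delta$. This is the constant $\fint_Xw$ if $\ker\Delta\ne\{0\}$, in which case $m(X)<\infty$, and it is $0$ otherwise.

\begin{Lem}\label{lem:bal}
Let $0\le w\in L^1\cap L^\infty$ and $\lambda>0$. There is a measurable set $E$, nondecreasing in $w$ up to null sets, with
\begin{equation}\label{eq:mE}
m(E)\le\frac2\lambda\int_{\{w>\lambda/2\}}w .
\end{equation}
There are also nonnegative functions $u_\delta\in D(A)$, $\delta>0$, which vanish a.e. outside $E$ and satisfy $u_\delta,Au_\delta\in L^\infty$, such that
\begin{equation}\label{eq:sweep}
\int w\,\xi\le(\lambda+\bar w)\int\xi+\sup_{\delta>0}\int\xi\,Au_\delta\qquad\text{for all }0\le\xi\in L^1 .
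\end{equation}
\end{Lem}

\begin{proof}
For $n\ge1$ and $\delta>0$, consider the map $u\mapsto G_{n+\delta}\big(w+(nu-\lambda)_+\big)$ on the positive cone of $L^1\cap L^\infty$. It preserves order, and is a contraction of ratio $n/(n+\delta)$. Its fixed point $u=u_{n,\delta}$ lies in $D(A)$ and solves
\begin{equation}\label{eq:pen}
(A+\delta)u+\min(nu,\lambda)=w .
\end{equation}
Starting from a supersolution of \eqref{eq:pen} in the cone, the iterates of the map decrease to $u$. So every such supersolution dominates $u$. It follows that $u_{n,\delta}$ is nonincreasing in $n$ and in $\delta$, nondecreasing in $w$, and bounded by $G_\delta w$. Put
$$u_\delta=\lim_{n\to\infty}u_{n,\delta},\qquad E=\bigcup_{j\ge1}\{u_{1/j}>0\}.$$
The union is increasing, and $E$ is nondecreasing in $w$.

Fix $\delta$. Let $z_n=(nu_{n,\delta}-\lambda)_+$ and $D_n=\{w+z_n>\lambda\}$. The fixed point equation gives
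$$nu_{n,\delta}=nG_{n+\delta}(w+z_n)\le\lambda+nG_{n+\delta}(w+z_n-\lambda)_+ .$$
Therefore $\int z_n\le\int_{D_n}(w+z_n-\lambda)$, and so
$$\lambda\,m(D_n)\le\int_{D_n}w\le\frac\lambda2m(D_n)+\int_{\{w>\lambda/2\}}w .$$
On $\{u_\delta>0\}$ we have $z_n\to\infty$, so this set lies in $\liminf D_n$. Fatou's lemma yields \eqref{eq:mE}.

The functions $\mu_n=\min(nu_{n,\delta},\lambda)=nu_{n,\delta}-z_n$ satisfy $0\le\mu_n\le\lambda$ and $\int\mu_n\le\int w$. They thus have a weak limit point $\mu$ in $L^2$, with $0\le\mu\le\lambda$. Passing to the limit in $u_{n,\delta}=G_\delta(w-\mu_n)$, we find $u_\delta\in D(A)$ and
$$w=\mu+\delta u_\delta+Au_\delta\le\lambda+\delta G_\delta w+Au_\delta .$$
In particular $Au_\delta$ is bounded. Finally, as $\delta\to0$, $\delta G_\delta w$ tends to $\bar w$ in $L^2$ and stays bounded in $L^\infty$. Hence $\int\xi\,\delta G_\delta w\to\bar w\int\xi$, and \eqref{eq:sweep} follows.
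\end{proof}

\begin{Pro}\label{pro:mean}
Let $1\le s<\infty$, $0\le w\in L^s$ and $\lambda>0$. There is an open set $\Omega$ with
\begin{equation}\label{eq:mO}
m(\Omega)\le\frac4\lambda\int_{\{w>\lambda/2\}}w
\end{equation}
such that either $\Omega=X$, or
\begin{equation}\label{eq:mean}
\int w\,g^2\le2\lambda\int g^2\qquad\text{for all $g\in L^2$ with $P_\Omega g=0$.}
\end{equation}
\end{Pro}

The first alternative will be harmless: $P_Xg=0$ means $g\in\ker A$, and then $Tg=0$.

\begin{proof}
If $m(X)<\infty$ and $\fint_Xw>\lambda$, then $\Omega=X$ satisfies \eqref{eq:mO}. Otherwise, choose nonnegative $w_j\in L^1\cap L^\infty$ increasing to $w$, so that $\bar w_j\le\lambda$. Let $E$ be the increasing union of the sets that Lemma \ref{lem:bal} attaches to the $w_j$, and let $\Omega$ be given by Lemma \ref{lem:open}. Then \eqref{eq:mO} holds.

Let $P_\Omega g=0$, so that $g\perp A\calF_E$. By \eqref{eq:sweep} and monotone convergence, it suffices to prove that
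\begin{equation}\label{eq:subh}
\int g^2Au\le0\qquad\text{for all $0\le u\in\calF_E$ with $u,Au\in L^\infty$.}
\end{equation}

We first approximate $g$. Put $V_n=1+n\one_{X\setminus E}$, and let $k_n\in\calF$ solve
$$\langle Ak_n,Av\rangle+\int V_nk_nv=\langle g,Av\rangle\qquad(v\in\calF).$$
The quantities $I_n=\|Ak_n\|_2^2+\int V_nk_n^2=\langle g,Ak_n\rangle$ are bounded by $\|g\|_2^2$. So $(k_n)$ is bounded in $\calF$, and its weak limit points lie in $\calF_E$. Since $g\perp A\calF_E$, we get $I_n\to0$. Set $g_n=g-Ak_n$. The equation for $k_n$ says that $g_n\in D(A)$ and $Ag_n=V_nk_n$. Thus $g_n\to g$ and $\one_EAg_n=\one_Ek_n\to0$ in $L^2$.

Next let $Q=tG_t$. Jensen's inequality gives $(Qg_n)^2\le Q(g_n^2)$, whence
$$g_n^2-Q(g_n^2)\le2g_n(g_n-Qg_n).$$
Multiply by $tu$, integrate, and use the symmetry of $Q$. This gives $\int g_n^2\,QAu\le2\int ug_n\,QAg_n$. As $t\to\infty$, $QAu\to Au$ in $L^2$ and boundedly, and $QAg_n\to Ag_n$ in $L^2$. Therefore
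$$\int g_n^2Au\le2\int_Eu\,g_n\,Ag_n .$$
Letting $n\to\infty$ proves \eqref{eq:subh}.
\end{proof}

\subsection{From the Riesz transform to harmonic functions}

We use the following form of Maurey's factorization theorem \cite{Ma}.

\begin{Lem}\label{lem:maurey}
Let $1<s<\infty$ and $b>0$. Let $\mathfrak q$ be a quadratic form, not necessarily positive, on a subspace $D$ of $L^{2s}$, with $\mathfrak q(g)\le b\|g\|_{2s}^2$. Then there is $w\ge0$ with $\|w\|_{s'}\le(2s-1)b$ and $\mathfrak q(g)\le\int wg^2$ for all $g\in D$.
\end{Lem}

\begin{proof}
Put $K=(2s-1)b$. For a finite family $(g_i)$ in $D$ and independent random signs $\epsilon_i$, Khintchine's inequality gives
$$\sum_i\mathfrak q(g_i)=\mathbb E\,\mathfrak q\Big(\sum_i\epsilon_ig_i\Big)\le K\Big\|\sum_ig_i^2\Big\|_s .$$
For $\xi\in L^s$, let $\Phi(\xi)$ be the infimum of $K\|(\xi+\sum g_i^2)_+\|_s-\sum\mathfrak q(g_i)$ over all such families. Then $\Phi$ is sublinear, and $-K\|\xi\|_s\le\Phi(\xi)\le K\|\xi_+\|_s$. By Hahn--Banach there is a linear form $\ell\le\Phi$. It is positive and has norm at most $K$, so it is given by some $w\ge0$ with $\|w\|_{s'}\le K$. Finally $\ell(-g^2)\le\Phi(-g^2)\le-\mathfrak q(g)$.
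\end{proof}

\begin{Pro}\label{pro:nec}
Assume that $T$ is of restricted weak type $(p,p)$. For every $S$ and $N\ge1$, there is an open set $\Omega$ with $m(\Omega)\le Nm(S)$ and
\begin{equation}\label{eq:nec}
\|\one_S\,T(I-P_\Omega)\|_{2\to2}\lesssim N^{-\sigma}.
\end{equation}
In particular, $(\mathrm H_p)$ holds.
\end{Pro}

\begin{proof}
Since $p>2$, the hypothesis gives $\|Tg\|_{L^2(S)}\lesssim m(S)^\sigma m(E)^{1/p}$ when $|g|\le\one_E$. Put $v=Nm(S)$, and suppose that $\|g\|_2^2\le v$ and $\|g\|_{2p}^{2p}\le v$. The sets $E_k=\{2^{k-1}<|g|\le2^k\}$ satisfy $m(E_k)\lesssim v\min(2^{-2k},2^{-2pk})$. Hence
$$\|Tg\|_{L^2(S)}\lesssim m(S)^\sigma\sum_{k\in\Z}2^km(E_k)^{1/p}\lesssim m(S)^\sigma v^{1/p}=N^{-\sigma}v^{1/2}.$$
By homogeneity, for all $g\in L^2\cap L^{2p}$,
$$\int_S|Tg|^2\le\kappa\big(\|g\|_2^2+v^{1/p'}\|g\|_{2p}^2\big),\qquad\kappa=CN^{-2\sigma}.$$
Apply Lemma \ref{lem:maurey}, with $s=p$, to $\mathfrak q(g)=\int_S|Tg|^2-\kappa\|g\|_2^2$. We obtain $w\ge0$ with $\|w\|_{p'}\le(2p-1)\kappa v^{1/p'}$ and
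$$\int_S|Tg|^2\le\int(\kappa+w)\,g^2 .$$
By truncation, this inequality extends to all $g\in L^2$. Now apply Proposition \ref{pro:mean} with $\lambda=4(2p-1)\kappa$. By \eqref{eq:mO},
$$m(\Omega)\le2\big(2\|w\|_{p'}/\lambda\big)^{p'}\le v .$$
In both alternatives of that proposition, $P_\Omega g=0$ implies $\int_S|Tg|^2\le(\kappa+2\lambda)\|g\|_2^2$. This is \eqref{eq:nec}, and $(\mathrm H_p)$ follows from \eqref{eq:harm}.
\end{proof}

\begin{Pro}\label{pro:necstrong}
If $T$ is bounded on $L^p$, then $(\mathrm H_p^*)$ holds.
\end{Pro}

\begin{proof}
Let $0\le W\in L^r$. By H\"older's inequality, Lemma \ref{lem:maurey} applies to $\mathfrak q(g)=\int W|Tg|^2$ on $L^2\cap L^p$, with $s=p/2$. It gives $w\ge0$ with $\|w\|_r\lesssim\|W\|_r$ and $\int W|Tg|^2\le\int wg^2$. By truncation and Fatou's lemma, this holds for all $g\in L^2$.

Let $\beta=\min(2,\frac{1+r}2)\in(1,r)$, and let $c>0$ be a small constant depending only on $p$. Let $\Omega_k$ be given by Proposition \ref{pro:mean}, applied to $w^\beta$ at the level $(c2^k)^\beta$. Then
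$$\sum_k2^{kr}m(\Omega_k)\lesssim\int w^\beta\sum_{k:\,c2^k<2w}2^{k(r-\beta)}\lesssim\int w^r\lesssim\|W\|_r^r .$$
Let $h_k$ be harmonic in $\Omega_k$, and put $g_k=\varphi(\Delta)h_k$. We discard the indices with $\Omega_k=X$, for which $\nabla h_k=0$. By \eqref{eq:mean} and H\"older's inequality,
$$\int w^tg_k^2\le2(c2^k)^t\|g_k\|_2^2\qquad(0\le t\le\beta).$$
Hence, for $k\le l$,
$$\int w|g_kg_l|\le\Big(\int w^\beta g_k^2\Big)^{\frac12}\Big(\int w^{2-\beta}g_l^2\Big)^{\frac12}\le2c\,2^{-\frac{(\beta-1)(l-k)}2}\,2^{\frac k2}\|g_k\|_2\,2^{\frac l2}\|g_l\|_2 .$$
Summing over all pairs, we get $\int w(\sum g_k)^2\le\sum2^k\|g_k\|_2^2$ if $c$ is small enough. Since $T\sum g_k=\sum\nabla h_k$, this proves $(\mathrm H_p^*)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:strong}]
Take $\varphi(x)=\sqrt x$. Theorem \ref{thm:main} follows from Propositions \ref{pro:suff} and \ref{pro:nec}, and Theorem \ref{thm:strong} from Propositions \ref{pro:suffstrong} and \ref{pro:necstrong}.
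\end{proof}

\subsection{The weak Bochner inequality}

Here $\varphi(x)=\sqrt x$, so that $A=\Delta^{1/2}$ and $T=\Rz$.

\begin{proof}[Proof of Theorem \ref{thm:bochner}(i)]
Fix $S$ and $N\ge1$. We look for an open set $U$ with $m(U)\le4Nm(S)$ and
\begin{equation}\label{eq:U}
\int_S|\nabla h|\lesssim N^{-a/2}m(S)^{1/2}\calE(h)^{1/2}\qquad\text{for all $h$ harmonic in $U$.}
\end{equation}
If $m(X)\le Nm(S)$, take $U=X$. Otherwise, apply Lemma \ref{lem:bal} to the operator $\Delta$, with $w=\one_S$ and $\lambda=1/N$, and note that $\bar w\le\lambda$. Let $U$ be the open set that Lemma \ref{lem:open} attaches to $E$. If $\xi\ge0$ is integrable and subharmonic in $U$, then $\int\xi\,\Delta u_\delta=\calE(\xi,u_\delta)\le0$. So \eqref{eq:sweep} gives \eqref{eq:MV} with $\tau=2/N$, and $(\mathrm B_a)$ gives \eqref{eq:U}.

We conclude by Proposition \ref{pro:suff}, used with a finite exponent $p_1>p$ such that $1-2/p_1\le a$.
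\end{proof}

For the converse, we must pass from the set $\Omega$ of Proposition \ref{pro:nec} to the given set $U$. We cut off a test function with a power of an equilibrium potential, in the spirit of Agmon's method \cite{Ag}.

\begin{proof}[Proof of Theorem \ref{thm:bochner}(ii)]
Let $S$, $U$ and $\tau$ satisfy \eqref{eq:MV}. We may assume $\tau<1$. Let $h$ be harmonic in $U$, and choose a field $F$ with $|F|\le\one_S$ and $\int F\cdot\nabla h=\int_S|\nabla h|$. Fix $N\ge1$ and $0<b<\frac12$.

\smallskip
\emph{Step 1: a test function.} Let $\Omega$ be given by Proposition \ref{pro:nec}. Taking adjoints in \eqref{eq:nec}, we get $\|(I-P_\Omega)\Rz^*F\|_2\lesssim N^{-\sigma}m(S)^{1/2}$. Hence there is $v\in\calF\cap C_c(\Omega)$ with
$$\|\Rz^*F-Av\|_2\le\epsilon:=CN^{-\sigma}m(S)^{1/2}.$$
Pairing with $Af$ gives
\begin{equation}\label{eq:test}
\Big|\int F\cdot\nabla f-\calE(v,f)\Big|\le\epsilon\,\calE(f)^{1/2}\qquad(f\in\calF).
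\end{equation}

\emph{Step 2: an equilibrium potential.} Choose $\kappa>0$ with $\kappa\|v\|_2^2\le2\epsilon^2$, and put $\calE_\kappa=\calE+\kappa\langle\cdot,\cdot\rangle$. The set $Z=\operatorname{supp}v\setminus U$ is a compact subset of $\Omega$. Let $e$ minimize $\calE_\kappa$ on the nonempty closed convex set
$$\mathcal K=\{f\in\calF_0(\Omega):f\ge1\text{ q.e. on }Z\}.$$
By truncation, $0\le e\le1$, and $e=1$ q.e. on $Z$.

If $0\le\zeta\in\calF_0(\Omega)$, then $e+t\zeta\in\mathcal K$ for $t>0$. Therefore
\begin{equation}\label{eq:super}
\calE_\kappa(e,\zeta)\ge0 .
\end{equation}
If instead $0\le\zeta\in\calF_0(U)$, then $(e-t\zeta)_+\in\mathcal K$, so $\calE_\kappa(e)\le\calE_\kappa((e-t\zeta)_+)\le\calE_\kappa(e-t\zeta)$. It follows that $\calE(e,\zeta)\le\calE_\kappa(e,\zeta)\le0$. Thus $e$ is subharmonic in $U$, and \eqref{eq:MV} yields
\begin{equation}\label{eq:esmall}
\int_Se\le\tau\,m(\Omega)\le\eta\,m(S),\qquad\eta:=\tau N .
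\end{equation}

\emph{Step 3: the cut-off.} Put
$$\rho=\Big(\frac{e+\eta}{1+\eta}\Big)^b,\qquad\nabla\rho=\frac{b\rho\,\nabla e}{e+\eta},\qquad Y^2=\calE(\rho v)+\epsilon^2 .$$
The function $(1-\rho)v$ vanishes q.e. outside $U$, so $\calE(v,h)=\calE(\rho v,h)$. By \eqref{eq:test},
\begin{equation}\label{eq:Y}
\int_S|\nabla h|\le2Y\calE(h)^{1/2}.
\end{equation}

It remains to estimate $Y$. Take $\zeta=(\rho v)^2/(e+\eta)$ in \eqref{eq:super}, and set $I=\|\rho v\nabla e/(e+\eta)\|_2$. We obtain $I^2\le2I\calE(\rho v)^{1/2}+\kappa\|v\|_2^2$. Hence $I^2\le4\calE(\rho v)+2\kappa\|v\|_2^2\le4Y^2$, that is,
$$\|v\nabla\rho\|_2\le2bY\le Y .$$
Next, $\nabla(\rho^2v)=\rho\big(\nabla(\rho v)+v\nabla\rho\big)$, and the bracket has $L^2$ norm at most $2Y$. So \eqref{eq:test} gives $\calE(v,\rho^2v)\le2Y(\|\rho F\|_2+\epsilon)$. From the identity $\calE(\rho v)=\calE(v,\rho^2v)+\|v\nabla\rho\|_2^2$ and the bound $\epsilon^2\le\epsilon Y$, we deduce
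$$(1-4b^2)\,Y\le2\|\rho F\|_2+3\epsilon .$$
By Jensen's inequality and \eqref{eq:esmall}, $\|\rho F\|_2^2\le\int_S(e+\eta)^{2b}\le(2\eta)^{2b}m(S)$. Therefore
$$Y\le C_b\big((\tau N)^b+N^{-\sigma}\big)m(S)^{1/2}.$$
Choose $N=\tau^{-b/(b+\sigma)}$. Then \eqref{eq:Y} is $(\mathrm B_a)$ with $a=2b\sigma/(b+\sigma)$. As $b$ ranges over $(0,\frac12)$, this exponent ranges over $\big(0,\frac{p-2}{2(p-1)}\big)$.
\end{proof}

\subsection{Quasi-Riesz transforms}

\begin{proof}[Proof of Theorem \ref{thm:quasi}]
Let $\varphi(x)=x^\gamma(1+x)^{1/2-\gamma}$. Then $\|\varphi(\Delta)h\|_2^2\simeq\calE(h)+\|\Delta^\gamma h\|_2^2$. So (i) follows from Propositions \ref{pro:suff}, \ref{pro:suffstrong}, \ref{pro:nec} and \ref{pro:necstrong}; a constant factor in $(\mathrm H_p^*)$ is absorbed by rescaling $W$. The first assertion of (ii) follows from (i), because $\|\Delta^\gamma h\|_2^2\le\|h\|_2^{2-4\gamma}\calE(h)^{2\gamma}$.

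Now assume $(\mathrm H_{p,\gamma})$. For $0<s\le1$, the function $\varphi_s(x)=s^{\gamma-1/2}(s+x)^{1/2}$ is admissible, and
$$\|\varphi_s(\Delta)h\|_2^2=s^{2\gamma}\|h\|_2^2+s^{2\gamma-1}\calE(h)\ge\max\big(\calE(h),\ \|h\|_2^{2-4\gamma}\calE(h)^{2\gamma}\big).$$
So Proposition \ref{pro:suff} applies uniformly in $s$. It gives $\|\nabla(s+\Delta)^{-1/2}\|_{q\to q}\lesssim s^{\gamma-1/2}$ for $2\le q<p$. Finally, the beta integral gives
$$x^{-\varepsilon}(1+x)^{\varepsilon-1/2}=c_\varepsilon\int_0^1(s+x)^{-1/2}s^{-\varepsilon-1/2}(1-s)^{\varepsilon-1}\,ds\qquad(x>0).$$
By the spectral theorem and Fatou's lemma, $\|\Rz_\varepsilon\|_{q\to q}\lesssim\int_0^1s^{\gamma-\varepsilon-1}(1-s)^{\varepsilon-1}ds$. This is finite for $0<\varepsilon<\gamma$.
\end{proof}

\section{Applications}

\subsection{Reverse H\"older inequalities on balls}

\begin{proof}[Proof of Corollary \ref{cor:balls}]
Inequality $(\mathrm{RH}_p)$ is the case $\gamma=\frac12$ of \eqref{eq:RHg}. We first show that \eqref{eq:RHg} implies $(\mathrm H_{p,\gamma})$ for $0<\gamma\le\frac12$, where $(\mathrm H_{p,1/2})$ means $(\mathrm H_p)$.

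Let $\mathcal M$ be the uncentered maximal operator, and $C_1$ its weak type $(1,1)$ constant. The case $N\le C_1$ is trivial. For $N>C_1$, put $\Omega=\{\mathcal M\one_S>C_1/N\}$. This open set contains almost all of $S$, and $m(\Omega)\le Nm(S)$. If $\Omega=X$, there is nothing to prove. Otherwise, take a Whitney covering of $\Omega$ by balls $B_i=B(x_i,\frac18d(x_i,X\setminus\Omega))$ such that the $2B_i$ have bounded overlap \cite[Proposition 4.1.15]{HKST}. Since $9B_i$ meets $X\setminus\Omega$, we have $m(S\cap B_i)\lesssim m(B_i)/N$. For $h$ harmonic in $\Omega$, H\"older's inequality and \eqref{eq:RHg} give
$$\int_{S\cap B_i}|\nabla h|^2\lesssim N^{\frac2p-1}\Big[\int_{2B_i}|\nabla h|^2+\Big(\int_{2B_i}h^2\Big)^{1-2\gamma}\Big(\int_{2B_i}|\nabla h|^2\Big)^{2\gamma}\Big].$$
Summing over $i$, with H\"older's inequality for the last term, proves $(\mathrm H_{p,\gamma})$. Assertion (ii) now follows from Theorem \ref{thm:quasi}.

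For (i), by Theorem \ref{thm:main} it suffices to show that $(\mathrm{RH}_p)$ implies $(\mathrm{RH}_{p_1})$ for some $p_1>p$. We use Gehring's lemma \cite[Theorem 3.22]{BB}: under (D), if $f\ge0$ satisfies $(\fint_Bf^s)^{1/s}\lesssim\fint_{2B}f$ on all balls for some $s>1$, then it does so for a larger $s$, with a possibly larger dilation factor.

The localization is standard. Let $h$ be harmonic in $2B_0$, where $B_0=B(x_0,R)$, and let $\nu$ satisfy $m(tB)\lesssim t^\nu m(B)$ for $t\ge1$. Put
$$\chi=\big(2-d(\cdot,x_0)/R\big)_+,\qquad a_0=\fint_{2B_0}|\nabla h|^2,\qquad f=\chi^\nu|\nabla h|^2+a_0 .$$
We check Gehring's hypothesis, with $s=p/2$, on a ball $B=B(x,t)$. If $t\le\chi(x)R/4$, it follows from $(\mathrm{RH}_p)$, since $2B\subset2B_0$ and $\chi\simeq\chi(x)$ on $2B$. In particular, by the choice of $\nu$, $\fint_{B_y}f^s\lesssim a_0^s$ for all the balls $B_y=B(y,\chi(y)R/4)$, $y\in2B_0$. If $t>\chi(x)R/4$, cover $B\cap2B_0$ by balls $B_y$ with $y\in B$ and with the $\frac15B_y$ disjoint. The latter lie in $2B$, so $(\fint_Bf^s)^{1/s}\lesssim a_0\le\fint_{2B}f$. The conclusion of Gehring's lemma on $B_0$ is $(\mathrm{RH}_{p_1})$.
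\end{proof}

\subsection{Changes of measure and conformal metrics}

\begin{proof}[Proof of Corollary \ref{cor:time}]
The space $\calF$, the form $\calE$, the harmonic functions and the measures $|\nabla h|^2dm$ do not change. Volumes and $L^r$ norms change by bounded factors. So $(\mathrm H_p^*)$ is preserved, and Theorem \ref{thm:strong} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Here $dm=\omega\,dx$ and $|\nabla h|=\omega^{-1/2}|Dh|$, where $D$ is the Euclidean gradient. We take for $d$ the Euclidean distance. The $A_{p/(p-2)}$ condition reads
\begin{equation}\label{eq:Ar}
\int_B\omega^{1-p/2}\,dx\lesssim|B|^{p/2}m(B)^{1-p/2}\qquad\text{for all discs }B .
\end{equation}
Harmonic functions are the Euclidean ones, so $\sup_B|Dh|^2\lesssim|B|^{-1}\int_{2B}|\nabla h|^2dm$. Together with \eqref{eq:Ar}, this gives $(\mathrm{RH}_p)$. Hence $(\mathrm R_p)$ holds by Corollary \ref{cor:balls}.

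Conversely, assume $(\mathrm R_p)$. Let $B_1$ be the unit disc of $\mathbb C$, and normalize $\omega$ so that $m(B_1)=1$. Fix an integer $k>\nu/2$, with $\nu>0$ as in the previous subsection. By doubling, the norms of $L^2(B_1,m)$ and $L^\infty(B_1)$ are uniformly equivalent on polynomials of degree at most $k$. So there is a real polynomial $P$ with $\|P\|_{L^\infty(B_1)}\lesssim1$ whose moments $c_j=\int_{B_1}\zeta^jP\,dm$ vanish for $0\le j<k$ and satisfy $c_k=1$. Put
$$f(z)=-\frac1{2\pi}\int_{B_1}\log|z-\zeta|\,P(\zeta)\,dm(\zeta).$$
Doubling gives $m(B(z,t))\lesssim t^{c}$ for $|z|\le2$ and $t\le3$, with some $c>0$. Hence $|f|\lesssim1$ for $|z|\le2$. For $|z|\ge2$,
$$f(z)=\frac1{2\pi}\operatorname{Re}\sum_{j\ge k}\frac{c_j}{jz^j},\qquad|c_j|\lesssim1 .$$
It follows that $f\in D(\Delta)$, $\Delta f=P\one_{B_1}$ and $\|f\|_p\lesssim1$. Moreover $|Df|\gtrsim1$ on the disc $B=B(R,1)$, for some $R>0$ depending only on the doubling constant. The formula $\Delta^{1/2}f=c\int_0^\infty(f-e^{-t\Delta}f)\,t^{-3/2}dt$ gives $\|\Delta^{1/2}f\|_p\lesssim\|f\|_p+\|\Delta f\|_p\lesssim1$. Therefore
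$$\int_B\omega^{1-p/2}\,dx\lesssim\|\nabla f\|_p^p\lesssim1,$$
while $m(B)\simeq1$. This is \eqref{eq:Ar} for $B$. The hypotheses and \eqref{eq:Ar} are invariant under Euclidean similarities and under multiplication of $\omega$ by constants. So \eqref{eq:Ar} holds for every disc.
\end{proof}

\subsection{Back to the Vicsek cable system}

We end by checking that the criterion recovers the known orders on the Vicsek cable system, without using its heat kernel. Balls of radius $t$ have measure $\simeq\max(t,t^\alpha)$, with $\alpha>1$. By \cite{DRY}, a function harmonic in $2B$, where $B=B(x_0,t)$, satisfies $\|\nabla h\|_{L^\infty(B)}\lesssim t^{-1}\fint_{2B}|h|$. Integration along geodesics gives $|h-h(x_0)|^2\le2t\int_{2B}|\nabla h|^2$ on $2B$. Applying the first estimate to $h$ and to $h-h(x_0)$, we get
$$\|\nabla h\|_{L^\infty(B)}^2\lesssim\min\Big(t^{-2}\fint_{2B}h^2,\ \max(1,t^{\alpha-1})\fint_{2B}|\nabla h|^2\Big).$$
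For $t\le1$, this already implies \eqref{eq:RHg}. For $t\ge1$, the geometric mean of the two bounds with weights $\frac{\alpha-1}{\alpha+1}$ and $\frac2{\alpha+1}$ contains no power of $t$. Since $\fint_B|\nabla h|^p\le\|\nabla h\|_{L^\infty(B)}^{p-2}\fint_B|\nabla h|^2$, we obtain \eqref{eq:RHg} with
$$\gamma=\gamma_p=\frac{\alpha+p-1}{p(\alpha+1)} .$$
By Corollary \ref{cor:balls} and the continuity of $p\mapsto\gamma_p$, $\Rz_\varepsilon$ is bounded on $L^p$ for $p>2$ and $0<\varepsilon<\gamma_p$. This is the range found in \cite{Fe} for Vicsek graphs. As $\gamma_p+\gamma_{p'}=1$, duality gives $\|\Delta^\gamma e^{-\Delta}f\|_q\lesssim\|\nabla f\|_q$ for $1<q<2$ and $\gamma_q<\gamma<1$, which is the positive result of \cite{DR} for these exponents.

\end{document}
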